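\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Expansivity of finitely renormalizable maps in the exponential family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form of Yoccoz's theorem in the dynamical plane of $e^z+c$. If $c$ is non-escaping and at most finitely renormalizable, and all cycles are repelling, then the iterates of every non-degenerate continuum have unbounded diameters. Nothing is assumed about the recurrence of $c$ or the size of its orbit. As a consequence, every closed forward invariant set which omits $c$ is hyperbolic. The moduli of puzzle annuli, which vanish in this family, are replaced by hyperbolic area.
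\end{abstract}

\section{Introduction}
The exponential maps $f_c(z)=e^z+c$ have a single singular value, and they share much of their combinatorics with the unicritical polynomials $z^d+c$. In both settings one cuts the dynamical or the parameter plane along pairs of rays landing together, and asks whether the sets which are never cut apart, the \emph{fibers}, are trivial. Rempe and Schleicher conjectured that all fibers in exponential parameter space are trivial \cite{RS}.

For polynomials which are at most finitely renormalizable and have only repelling cycles, triviality is proved in two steps. The first shows that puzzle pieces shrink to points in the dynamical plane. It is due to Yoccoz in degree two \cite{H} and to Kahn and Lyubich in higher degree \cite{KL1,KL2}. The second carries the result to the parameter plane \cite{H,AKLS}. Both rest on lower bounds for the moduli of the annuli between puzzle pieces.

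In the exponential family the pieces are unbounded and these annuli have modulus zero. Moreover the maps between pieces have infinite degree, while the estimates of \cite{KL1,KL2} depend on the degree. Earlier results therefore assume that the singular value is non-recurrent. Benini proved triviality of fibers for Misiurewicz parameters \cite{B1} and rigidity for combinatorially non-recurrent parameters \cite{B2}. Expansion properties of non-recurrent maps are established in \cite{RvS,B2} and used in \cite{BL}. A priori bounds for another class of entire functions, formulated in terms of critical points, were recently obtained in \cite{NDR}; we do not use them.

This paper addresses the first step for recurrent exponential maps. Its statement has to be adapted, because nests of exponential puzzle pieces do not shrink to points. They contain rays, and already for Misiurewicz maps they can contain indecomposable continua \cite{DJM,R2}. A fiber of a polynomial is a continuum whose iterates have bounded diameters, and Yoccoz's theorem says that it is a point. We show that for exponential maps every continuum with this property is a point.

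We call $c$ a \emph{Yoccoz parameter} if it is non-escaping, all cycles of $f_c$ are repelling, and $f_c$ is non-renormalizable with respect to the puzzle generated by some finite set of periodic rays (Definition \ref{yoccoz}). The rays may have any period, so finitely many renormalizations are allowed.

\begin{thm}\label{main}{\bf Expansivity.}
Let $c$ be a Yoccoz parameter and let $Z\subset\C$ be a continuum with more than one point. Then
\[\sup_{t\ge0}\ \diam f_c^t(Z)=\infty .\]
\end{thm}

Thus $f_c$ is continuum-wise expansive, in the terminology of Kato \cite{Ka}, with an arbitrarily large constant. There is no restriction on the address of $c$, on the speed of its recurrence, or on the length of central cascades. The conclusion fails in the presence of a Siegel disk or a Cremer point \cite{PM}.

The first consequence is a version of Ma\~n\'e's theorem \cite{Ma}. It was known for non-recurrent $c$ \cite[Theorem A]{B2}. Here the set $K$ may meet the $\omega$-limit set of a recurrent singular value.

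\begin{cor}\label{mane}{\bf Hyperbolic sets.}
Let $c$ be a Yoccoz parameter, and let $K\subset\C$ be a closed set with $f_c(K)\subset K$ and $c\notin K$. Then $\inf_K|(f_c^n)'|\to\infty$ as $n\to\infty$.
\end{cor}

The second says that the mechanism behind the examples in \cite{DJM,R2}, stretching at the asymptotic value, is the only way in which a continuum of non-escaping points can arise.

\begin{cor}\label{fold}{\bf Non-escaping continua.}
Let $c$ be a Yoccoz parameter and let $Z$ be a continuum with more than one point which contains no escaping point. Then for every $M>0$ some iterate of $Z$ has diameter greater than $M$ and meets $\{\Re z<-M\}$. In particular, $c$ lies in the closure of the forward orbit of $Z$.
\end{cor}

We do not prove that parameter fibers of Yoccoz parameters are trivial, nor that a ray lands at $c$. The end of Section \ref{sec:fibers} explains what is missing.

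The proof measures a continuum in a puzzle piece by the number of hyperbolic unit balls needed to cover it. We bound this number by a multiple of its own square root. The inequality is modeled on the Covering Lemma and the Quasi-Additivity Law of \cite{KL1}. We derive it from the fact that a puncture adds at most $2\pi$ to the hyperbolic area, whatever the degree of the map. The use of this fact to control wandering sets comes from Ye's proof of Sullivan's theorem \cite{Y}; see also \cite{PRW}.

Section \ref{sec:rays} recalls rays and puzzles, and Section \ref{sec:yoccoz} contains the combinatorics of Yoccoz parameters. Section \ref{sec:area} proves three estimates in hyperbolic geometry. In Section \ref{sec:fibers} we deduce the corollaries, and the last section proves Theorem \ref{main}.

We write $f=f_c$, $z_t=f^t(z)$, $c_t=f^t(c)$ and $Z_t=f^t(Z)$. Distances and diameters are Euclidean unless stated otherwise, and $D(z,r)$ is a Euclidean disk. The letter $C$ denotes absolute constants.

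\section{Dynamic rays and puzzle pieces}\label{sec:rays}
We only need periodic rays. Their existence is proved in \cite{SZ} and their landing in \cite{R1}. Let $\sigma$ be the shift on $\Z^\N$.

\begin{thm}{\bf Periodic dynamic rays.}
Let $c$ be non-escaping. For every periodic sequence $s\in\Z^\N$ there is an injective curve $g_s:(0,\infty)\to\C$ such that $f(g_s(t))=g_{\sigma s}(e^t-1)$. As $t\to\infty$, $\Re g_s(t)\to+\infty$ and $\Im g_s(t)$ converges. As $t\to0$, $g_s(t)$ converges to a repelling or parabolic periodic point. Distinct sequences give disjoint curves.
\end{thm}

A \emph{graph} $\Gamma$ is the union of finitely many cycles of periodic rays, at least one, with their landing points. It is closed, $f(\Gamma)=\Gamma$, and for some $R_0$
\begin{equation}\label{strip}
\Gamma\subset\{\Re z\ge-R_0,\ |\Im z|\le R_0\}.
\end{equation}
If $z$ lies on a ray of $\Gamma$, then $\Re z_t\to+\infty$.

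The sets $\Gamma_n=f^{-n}(\Gamma)$ increase with $n$. The components of $\C\setminus\Gamma_n$ are the \emph{pieces of depth $n$}. A piece is \emph{singular} if it contains $c$. The singular piece of depth $n$, which exists unless $c\in\Gamma_n$, is denoted by $Y_n$. Each ray of $\Gamma$ has two \emph{sides}, and $f$ permutes the finite set of all sides.

\begin{lem}\label{pieces}{\bf Properties of pieces.}
\begin{itemize}
\item[(a)] Pieces are simply connected, and any two are nested or disjoint. A piece of depth $n+1$ is a component of $f^{-1}(W)$ for a piece $W$ of depth $n$. If $W$ is not singular, it is mapped conformally onto $W$. If $W$ is singular, then $f^{-1}(W)$ is a single piece.
\item[(b)] A compact set meets only finitely many pieces of each depth.
\item[(c)] Each side borders exactly one piece of each depth. We call these \emph{boundary pieces}. Every piece whose closure meets $\Gamma$ is a boundary piece.
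\end{itemize}
\end{lem}
\begin{proof}
The set $\Gamma\cup\{\infty\}$ is connected and $f:\C\to\C\setminus\{c\}$ is a universal covering. This gives (a). Since $f^n$ is a local homeomorphism, $\Gamma_n$ is locally an arc or a star with finitely many edges, which gives (b). Since $f$ permutes the rays of $\Gamma$, the number of edges of $\Gamma$ is the same at $z\in\Gamma$ and at $f(z)$. Hence $\Gamma_n$ coincides with $\Gamma$ near every point of $\Gamma$, and (c) follows.
\end{proof}

\section{Yoccoz parameters}\label{sec:yoccoz}
\begin{defn}\label{yoccoz}
A non-escaping parameter $c$ is a \emph{Yoccoz parameter} if all cycles of $f_c$ are repelling and there is a graph $\Gamma$ with the following property: there is no $p\ge1$ such that $c$ and $c_p$ lie in the same piece of every depth.
\end{defn}

This is the form in which finite renormalizability enters Yoccoz's theorem, where $\Gamma$ is taken from the last renormalization. From now on $c$ is a Yoccoz parameter and $\Gamma$ is such a graph. Exponential maps have no wandering domains and no Baker domains \cite{BR,EL}, so the Julia set of $f$ is $\C$.

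\begin{lem}\label{boundary}{\bf Boundary pieces.}
There is $k\ge1$ such that no boundary piece of depth $k$ is singular, and no bounded orbit stays forever in boundary pieces of depth $k$.
\end{lem}
\begin{proof}
Let $p$ be a common period of the rays of $\Gamma$, so that $f^p$ fixes every side. Suppose that singular boundary pieces of all depths exist. Then one side borders every $Y_n$, so $f^p(Y_{n+p})\subset Y_n$ for all $n$, contrary to Definition \ref{yoccoz}. We can therefore choose $k$ so that no boundary piece of depth $k-1$ is singular. We also take $k$ so large that two sides bordering the same piece of depth $k-1$ border the same piece of every depth.

Suppose that $(z_t)$ is bounded and each $z_t$ lies in a boundary piece $W_t$ of depth $k$. Let $\ell$ be a side bordering $W_0$. The map $f$ sends $W_t$ conformally onto a boundary piece of depth $k-1$ containing $W_{t+1}$. By the choice of $k$ and induction, $f^t(\ell)$ borders $W_t$ for all $t$. So $W_{t+p}=W_t$. Composing inverse branches gives a branch $\psi:W_0\to W_0$ of $f^{-p}$ which preserves $\ell$ and satisfies $\psi^n(z_{np})=z_0$.

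Let $\alpha$ be the landing point of the ray of $\ell$. On a one-sided neighborhood of a point of this ray near $\alpha$, $\psi^n$ agrees with the local branch of $f^{-np}$ fixing $\alpha$. The family $(\psi^n)$ is normal, so $\psi^n\to\alpha$ locally uniformly on $W_0$. As $z_0\ne\alpha$, the sequence $(z_{np})$ has no limit point in $W_0$.

Its limit points therefore lie in $\Gamma_k$. They have bounded orbits, so $f^k$ maps them to landing points. Thus $z_{np+k}$ approaches a finite set of repelling fixed points of $f^p$, and so is eventually equal to one of them. This is impossible, because the orbit avoids $\Gamma$.
\end{proof}

\subsubsection*{A combinatorial property of recurrent parameters}
We say that $c$ is \emph{combinatorially recurrent} if every $Y_n$ exists and contains some $c_t$ with $t\ge1$. By Definition \ref{yoccoz} it then contains infinitely many. Put
\[m(N)=\min\{t\ge1:\ f^t(Y_N)\cap Y_N\ne\emptyset\}.\]
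Two visits of any orbit to $Y_N$ are at least $m(N)$ steps apart. The next lemma is a form of the classical fact that a singular piece has at least two children \cite{H,AKLS}.

\begin{lem}\label{slow}{\bf Pieces with slow returns.}
If $c$ is combinatorially recurrent, then $m(N)\ge N/3$ for infinitely many $N$.
\end{lem}
\begin{proof}
Fix $N$ and let $p=t_1<t_2<\dots$ be the return times of $c$ to $Y=Y_N$. Put $P=Y_{N+p}$. Two points in one piece of depth $N+q$ visit $Y$ at the same times up to time $q$. In particular all points of $P$ first return to $Y$ at time $p$. By Lemma \ref{pieces}(a), $f^{p-1}$ maps $P$ conformally onto $f^{-1}(Y)$.

We claim that some $c_{t_j}$ lies outside $P$. Otherwise $c_{lp}\in P$ for all $l\ge0$. For $n\ge N$ the set $P\cap f^{-p}(Y_n)$ is connected, since $f^{-1}(Y_n)$ is. So if all $c_{lp}$ lie in $Y_n$, then they all lie in $Y_{n+p}$. By induction $c_p\in Y_n$ for all $n$, contrary to Definition \ref{yoccoz}.

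Let $j\ge1$ be least with $c_{t_j}\notin P$. Then $t_i=ip$ for $i\le j$. Put $N'=N+t_{j+1}$. We show that $m(N')\ge t_{j+1}$. Suppose that $f^t(Y_{N'})$ meets $Y_{N'}$ for some $1\le t<t_{j+1}$. Then $c_t\in Y_{N'-t}\subset Y$, so $t=ip$ with $1\le i\le j$. Applying $f^{(j-i)p}$, we find that $c_{(j-i)p}$ and $c_{jp}$ lie in one piece of depth $N+q$, where $q=t_{j+1}-t_j$. The first of these points lies in $P$, and the second first returns to $Y$ at time $q$. Hence $q=p$ and $c_{jp}\in P$, a contradiction.

Since $t_{j+1}\ge t_2\ge2m(N)$, we have
\[m(N')\ge N'-N\ge2m(N).\]
Iterating gives depths $N_i$ whose increments $d_i=N_i-N_{i-1}$ satisfy $m(N_i)\ge d_i$ and $d_{i+1}\ge2d_i$. So $N_i\le N_0+2d_i\le3m(N_i)$ for large $i$.
\end{proof}

\section{Covering numbers and hyperbolic area}\label{sec:area}
We write $\rho_U$ and $\area_U$ for the hyperbolic density and area of $U$, with curvature $-1$. For a disconnected open set they are defined componentwise. Put $d_U(z)=\dist(z,\partial U)$. If $U$ is simply connected, Koebe's theorems give three facts:
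\begin{itemize}
\item $1/(2d_U)\le\rho_U\le2/d_U$;
\item $\rho_U$ varies by at most an absolute factor on a hyperbolic unit ball;
\item if $z,w$ are at hyperbolic distance at most $L$, then
\begin{equation}\label{koebe}
|z-w|\le e^{2L}d_U(z).
\end{equation}
\end{itemize}

\begin{defn}
Let $U\ne\C$ be a simply connected domain and $Z\subset U$ a compact set. The \emph{covering number} $n(Z,U)$ is the least number of hyperbolic unit balls of $U$ needed to cover $Z$.
\end{defn}

By the Schwarz--Pick lemma, holomorphic maps, and in particular inclusions, do not increase covering numbers. A continuum has hyperbolic diameter at most $2n(Z,U)$.

The first lemma controls a pullback through the singular value. A bound on the Euclidean diameter takes the place of a bound on the degree.

\begin{lem}\label{pullback}{\bf Pulling back.}
Let $B\ge1$ and let $Z$ be a continuum of diameter at most $B$. Let $U\neq\C$ be a simply connected domain containing $f(Z)$, and let $\Delta$ be a disk of radius $2B$ centered on $Z$. Let $U'$ be the component of $f^{-1}(U)\cap\Delta$ containing $Z$. Then $U'$ is simply connected, $f$ is at most $2B$-to-one on $U'$, and
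\[n(Z,U')\le C_1\,n(f(Z),U),\]
where $C_1\ge1$ depends only on $B$.
\end{lem}
\begin{proof}
Components of $f^{-1}(U)$ are simply connected, hence so is $U'$. The bound on the valence holds on all of $\Delta$.

For $z\in Z$ and $w=f(z)$ we have $|f(z')-w|\le|w-c|(e^{|z'-z|}-1)$. Hence
\begin{equation}\label{inner}
d_{U'}(z)\ge\min\bigl\{B,\ \log(1+d_U(w)/|w-c|)\bigr\}.
\end{equation}
The set $f(Z)$ is covered by at most $C\,n(f(Z),U)$ disks of the form $\beta=D(w_0,d/4)$, with $d=d_U(w_0)$. Fix one and put $\kappa=\min\{1,d/|w_0-c|\}$. On $\beta$ we have $d_U(w)/|w-c|\ge3\kappa/5$. So by \eqref{inner}, $d_{U'}\ge\kappa/3$ on $Z\cap f^{-1}(\beta)$.

If $\kappa<1$, then $f^{-1}(\beta)$ consists of the $2\pi i\Z$-translates of a set of diameter at most $\kappa$, and $Z$ meets at most $B+1$ of them. If $\kappa=1$, we just use $\diam Z\le B$. In both cases $Z\cap f^{-1}(\beta)$ is a union of at most $CB^2$ sets of diameter at most $\kappa/12$. Each of these lies in a hyperbolic unit ball of $U'$.
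\end{proof}

The second lemma is a case of the Gauss--Bonnet formula; compare \cite{Y,PRW}.

\begin{lem}\label{puncture}{\bf Punctures.}
Let $U\ne\C$ be a simply connected domain and $F\subset U$ a finite set. For every Borel set $G\subset U\setminus F$,
\[\area_{U\setminus F}(G)\le\area_U(G)+2\pi\,\#F.\]
\end{lem}
\begin{proof}
Take $U$ to be the unit disk and put $u=\log(\rho_{U\setminus F}/\rho_U)\ge0$. Off $F$ we have $\Delta u=\rho_{U\setminus F}^2-\rho_U^2\ge0$. Also $u\to0$ at the unit circle, because $U\setminus F$ contains large hyperbolic balls about points near the circle.

For $r$ near $1$, the mean of $u$ on $|z|=r$ is thus a non-negative convex function of $\log r$ tending to $0$. So the outward flux of $u$ through this circle is non-positive. The outward flux through a small circle about a puncture tends to $-2\pi$. Green's formula gives $\int\Delta u\le2\pi\,\#F$.
\end{proof}

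The third lemma turns a bound on area into a bound on covering numbers.

\begin{lem}\label{sqrt}{\bf Square root inequality.}
Let $U\subset Y\ne\C$ be simply connected domains and $Z\subset U$ a continuum. Let $E$ be the $1$-neighborhood of $Z$ in the hyperbolic metric of $U$. Then
\[n(Z,Y)\le1+C\sqrt{\area_Y(E)\ n(Z,U)}.\]
\end{lem}
\begin{proof}
Let $y_1,\dots,y_l$ be a maximal $1$-separated subset of $Z$ in the metric of $U$. Then $l\le C\,n(Z,U)$. The unit balls $b_j$ of $U$ about these points cover $Z$, and the concentric balls of radius $1/2$ are disjoint subsets of $E$. On $b_j$ the ratio $\rho_Y/\rho_U$ is comparable to its value $s_j$ at $y_j$. Hence, writing $\diam_Y$ for hyperbolic diameter in $Y$,
\[\diam_Y b_j\le Cs_j,\qquad\sum_js_j^2\le C\area_Y(E).\]

Let $x_1,\dots,x_h$ be a maximal $1$-separated subset of $Z$ in the metric of $Y$, so that $n(Z,Y)\le h$. We may assume $h\ge2$. The balls $\beta_i$ of $Y$ with centers $x_i$ and radius $1/2$ are disjoint. The continuum $Z$ joins the center of each $\beta_i$ to its boundary. So the $Y$-diameters of those $b_j$ which meet $\beta_i$ add up to at least $1/2$. Each $b_j$ has $Y$-diameter at most $2$, so it meets at most $C$ of the $\beta_i$. Therefore
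\[h\le C\sum_js_j\le C\Bigl(l\sum_js_j^2\Bigr)^{1/2}.\qedhere\]
\end{proof}

\section{Fibers and expansivity}\label{sec:fibers}
The dynamical fiber of a point consists of the points from which it cannot be separated by two (pre)periodic rays landing together \cite{B1}. By Corollary \ref{fold}, the non-escaping part of a fiber contains no non-degenerate continuum whose orbit stays away from $c$. In this section we assume Theorem \ref{main} and deduce the two corollaries. We first make the theorem uniform.

\begin{lem}\label{shrink}{\bf Shrinking lemma.}
For all $B,M>0$ and $0<\eps\le1$ there is $N$ with the following property. If a continuum $Z$ meets $\{\Re z\ge-M\}$ and $\diam Z_t\le B$ for $0\le t\le N$, then $\diam Z<\eps$.
\end{lem}
\begin{proof}
Suppose there is a counterexample $Z^N$ for each $N\ge1$. For $z\in Z^N$ there is $w\in Z^N$ with $|w-z|=\eps/2$. Then $B\ge|f(w)-f(z)|\ge e^{\Re z}\eps/4$. So the real parts of the $Z^N$ are uniformly bounded. After translations in $2\pi i\Z$, which do not change their images, the $Z^N$ lie in a fixed compact set. A Hausdorff limit contradicts Theorem \ref{main}.
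\end{proof}

\begin{proof}[Proof of Corollary \ref{mane}: Hyperbolic sets]
Choose $0<r<1$ with $K\cap D(c,r)=\emptyset$. By invariance $K\subset\{\Re z\ge\log r\}$. Let $N$ be given by Lemma \ref{shrink} for $B=2$, $M=-\log r$ and $\eps=r/2$. Put $\delta=(r/2)^{N+1}$.

Fix $z\in K$ and $n\ge1$, and pull back $U_0=\overline{D(z_n,\delta)}$ along the orbit to sets $U_j\ni z_{n-j}$. On a closed disk of radius $r/2$ centered on $K$, the branches of $f^{-1}$ are defined and have derivative at most $2/r$. So if $U_j\subset\overline{D(z_{n-j},r/2)}$, then $U_{j+1}$ is a univalent pullback of diameter at most $2$. This inclusion holds for $j\le N$ by the choice of $\delta$, and then for $j>N$ by Lemma \ref{shrink} and induction.

Thus all pullbacks are univalent and have diameter at most $2$. By Lemma \ref{shrink} again, $\diam U_n\to0$ uniformly in $z$. Cauchy's estimate gives $|(f^n)'(z)|\ge\delta/\diam U_n$.
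\end{proof}

\begin{proof}[Proof of Corollary \ref{fold}: Non-escaping continua]
Suppose that every $Z_t$ of diameter greater than $M$ lies in $H=\{\Re z\ge-M\}$. By Montel's theorem some point of $D(c,e^{-M})$ has an iterate on a ray of $\Gamma$. Pulling back a tail of that ray gives a curve of escaping points from $D(c,e^{-M})$ to infinity, along which $\Re z\to+\infty$ and $\Im z$ is bounded.

The preimage of this curve consists of the $2\pi i\Z$-translates of a curve which lies in a horizontal strip and joins $\C\setminus H$ to $+\infty$. The sets $Z_t$ avoid all these curves. Hence there is $h$ such that every $Z_t$ of diameter greater than $M$ has vertical extent at most $h$.

Say that a continuum \emph{crosses at $x$} if it lies in $\{x\le\Re z\le x+1\}$ and meets both boundary lines. By Theorem \ref{main}, some $Z_t$ contains a continuum $A_0$ crossing at some $x$, which we can take as large as we like. Then $\diam f(A_0)\ge e^x>M$. So the real parts of $f(A_0)$ fill an interval of length at least $e^x-h$ in $[-M,\infty)$. For large $x$, it follows that $f(A_0)$ contains a continuum $A_1$ crossing at some $x'\ge x+1$.

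Continuing, we obtain continua $A_{j+1}\subset f(A_j)$ whose real parts tend to infinity. By compactness some point of $A_0$ has its $j$-th iterate in $A_j$ for every $j$. So $Z$ contains an escaping point, a contradiction.
\end{proof}

Two things separate these results from the conjecture of \cite{RS} at Yoccoz parameters. First, our constants depend on the bound for the diameters. When $c$ is recurrent its orbit is unbounded, and we have no such bound for the end pieces of the rays in its fiber. Second, passing to the parameter plane requires comparing two maps with the same combinatorics, which we do not do.

\section{Triviality of continua with bounded diameters}
In this section we prove Theorem \ref{main}. Fix $B\ge1$. A \emph{$B$-continuum} is a continuum $Z$ with more than one point such that $\diam Z_t\le B$ for all $t\ge0$. Images of $B$-continua are $B$-continua. We must show that there are none.

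Call $Z$ \emph{uncut} if its forward orbit avoids $\Gamma$. Then $Z$ lies in one piece of each depth $d$, and we write $n_d(Z)$ for its covering number in that piece. By Lemmas \ref{pieces}(a) and \ref{pullback}, an uncut $B$-continuum satisfies
\begin{equation}\label{passes}
n_{d+s}(Z)\le C_1^{\,j}\,n_d(Z_s),
\end{equation}
where $j$ is the number of times $t\in\{1,\dots,s\}$ at which the piece of depth $d+s-t$ containing $Z_t$ is singular.

The theorem will follow from three propositions. Their constants depend only on $f$, $\Gamma$ and $B$.

\begin{prop}\label{uncut}{\bf Reduction to a nest.}
Every $B$-continuum contains an uncut $B$-continuum.
\end{prop}

\begin{prop}\label{zero}{\bf Bound at depth zero.}
There is $C_2$ such that $n_0(Z)\le C_2$ for every uncut $B$-continuum $Z$.
\end{prop}

\begin{prop}\label{apriori}{\bf A priori bounds.}
There is $C_3$ with the following property. Let $N\ge1$ satisfy $m(N)\ge N/3$, and let $Z$ be an uncut $B$-continuum whose orbit enters $Y_N$ infinitely often. Then $n(Z_t,Y_N)\le C_3$ whenever $Z_t\subset Y_N$.
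\end{prop}

We begin with an observation about the far right. With $R_0$ as in \eqref{strip}, put
\[S=\{\Re z\ge R,\ |\Im z|\le R_0+2B\}.\]
Choose $R$ so large that $e^{R-B}\ge2B+2$, and that $S$ contains every $w$ with $|w-c|\ge e^{R-B}$ and $\dist(w,\Gamma)\le2B$.

Let $Z$ be a $B$-continuum such that $Z_0,\dots,Z_{s-1}$ all meet $S$, and let $z\in Z$. For $t<s$ we have $|z_{t+1}-c|\ge e^{R-B}$. So the branch of $f^{-1}$ sending $z_{t+1}$ to $z_t$ is defined on $D(z_{t+1},2B)$ and has derivative at most $1/2$ there. Consequently:
\begin{itemize}
\item[($*$)] a branch of $f^{-s}$ is defined on $D(z_s,2B)$, it maps $Z_s$ onto $Z$, and $\diam Z\le2^{-s}B$.
\end{itemize}
In particular, the iterates of a $B$-continuum cannot all meet $S$.

\begin{proof}[Proof of Proposition \ref{uncut}: Reduction to a nest]
Let $Z$ be a $B$-continuum. The orbit of a point on a ray of $\Gamma$ eventually stays in $S$. So by ($*$) no iterate of $Z$ meets a ray of $\Gamma$.

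Next we show that $f$ is injective on $Z$. The point $c$ is not in $f(Z)$. Suppose it lies in a bounded component $U$ of $\C\setminus f(Z)$. By the maximum principle all iterates of $U$ have diameter at most $2B$. The iterates of $f$ are then normal on $U$, which is impossible since the Julia set is $\C$. So some arc joins $c$ to infinity avoiding $f(Z)$. The set $Z$ lies in one component of the preimage of the complement of this arc, and $f$ is injective on that component.

The same applies to each $Z_t$, so all iterates of $f$ are injective on $Z$. The landing points of $\Gamma$ form a finite invariant set, so only finitely many points of $Z$ are ever mapped into it. Choose $z\in Z$ outside this finite set, and a small closed disk about $z$ which avoids it. The component containing $z$ of the intersection of $Z$ with this disk has more than one point, and it is uncut.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}: Bound at depth zero]
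Let $k$ be given by Lemma \ref{boundary} and put
\[L=\{-R_0-1\le\Re z\le R,\ |\Im z|\le R_0+1\}.\]
By Lemma \ref{pieces}(b) and (c) there is $0<\delta\le1$ such that any piece of depth $k$ containing a point of $L$ within distance $\delta$ of $\Gamma$ is a boundary piece. There are three cases.

\emph{Case 1: $\dist(Z,\Gamma)\ge\delta$.} Then $n_0(Z)\le C(B/\delta)^2$.

\emph{Case 2: $Z$ meets $S$.} Let $s\ge1$ be the first time at which $Z_s$ misses $S$, and let $z\in Z$. Since $|z_s-c|\ge e^{R-B}$ and $z_s\notin S$, the disk $D(z_s,2B)$ avoids $\Gamma$. By ($*$) it has a univalent pullback containing $Z$. This pullback avoids $\Gamma$, because $\Gamma$ is forward invariant. The set $Z_s$ lies in the closed concentric disk of half the radius, so $n_0(Z)\le C$.

\emph{Case 3: neither holds.} Then $Z$ contains a point of $L$ within distance $\delta$ of $\Gamma$, so it lies in a boundary piece of depth $k$. By Lemma \ref{boundary} this cannot hold for all $Z_t$. Let $s$ be the first time at which $Z_s$ falls under Case 1 or Case 2. For $t\le s-k$ the piece of depth $s-t$ containing $Z_t$ lies in a boundary piece of depth $k$, and so is not singular. Now \eqref{passes} gives
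\[n_0(Z)\le n_s(Z)\le C_1^k\,n_0(Z_s).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}: A priori bounds]
Write $Y=Y_N$ and call $t$ a \emph{visit} if $Z_t\subset Y$. Let $b$ be the supremum of $n(Z_t,Y)$ over all visits. By \eqref{passes} and Proposition \ref{zero}, $b\le C_1^NC_2$ is finite. We will show that
\begin{equation}\label{self}
n(Z_t,Y)\le1+C'\sqrt b\qquad\text{at every visit,}
\end{equation}
where $C'$ does not depend on $N$ or $Z$. Then $b\le1+C'\sqrt b$, and the proposition follows.

To prove \eqref{self} we may assume $t=0$. Let $v$ be the first visit with $v\ge2N$. Visits are at least $N/3$ apart, so there are at most $7$ of them in $[0,v]$, including $0$ and $v$.

\smallskip
\emph{Step 1: a smaller domain around $Z$.} For $0\le t\le v$ let $W_t$ be the piece of depth $N+v-t$ containing $Z_t$. If $W_t$ is singular, then $W_t\subset Y$ and $t$ is a visit. So at most $6$ of $W_1,\dots,W_v$ are singular.

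Define simply connected domains $U_t$, with $Z_t\subset U_t\subset W_t$, backwards from $U_v=Y$. If $W_{t+1}$ is not singular, let $U_t$ be the conformal pullback of $U_{t+1}$ containing $Z_t$. If $W_{t+1}$ is singular, let $U_t$ be obtained from $U_{t+1}$ by Lemma \ref{pullback}. Then $U=U_0\subset Y$ satisfies
\begin{equation}\label{small}
n(Z,U)\le C_1^6\,b,
\end{equation}
and $f^t$ is at most $(2B)^6$-to-one on $U$ for every $t\le v$.

\smallskip
\emph{Step 2: the images of $U$ have bounded overlap.} Suppose that $f^s(U)$ meets $f^t(U)$, where $0\le s\le t\le v$. Applying $f^{v-t}$, we see that $W_{v-(t-s)}$ meets $Y$. It has depth at least $N$, so it lies in $Y$, and $v-(t-s)$ is a visit. For given $t$ this leaves at most $7$ values of $s$. Hence no point lies in more than $7$ of the sets $f^t(U)$, $0\le t\le v$.

\smallskip
\emph{Step 3: the area bound.} Let $E$ be the $1$-neighborhood of $Z$ in the hyperbolic metric of $U$. Put
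\[\Omega=\C\setminus(\Gamma\cup\{c_0,\dots,c_{2N-1}\}),\]
and let $N<t\le2N$. The singular values of $f^t$ are among the removed points. So $f^t:f^{-t}(\Omega)\to\Omega$ is a covering, and hence a local isometry of hyperbolic metrics. Moreover $f^{-t}(\Omega)$ is disjoint from $\Gamma_N$, and it contains $E$ up to a countable set. By the Schwarz--Pick lemma,
\[\rho_Y\le(\rho_\Omega\circ f^t)\,|(f^t)'|\]
almost everywhere on $E$. With the valence bound of Step 1, this gives
\[\area_Y(E)\le(2B)^6\area_\Omega(f^t(E)).\]

Let $G$ be the union of the $N$ sets $f^t(E)$, $N<t\le2N$. Sum the last inequality over $t$ and use Step 2. Then apply Lemma \ref{puncture} in each piece of depth $0$. We obtain
\[N\area_Y(E)\le7(2B)^6\area_\Omega(G)\le7(2B)^6\bigl(\area_{\C\setminus\Gamma}(G)+4\pi N\bigr).\]
The map $f^t$ sends $U$ into a piece of depth $0$. So $f^t(E)$ lies in the hyperbolic $1$-neighborhood of $Z_t$ in that piece. By Proposition \ref{zero}, this neighborhood is covered by $C_2$ balls of radius $2$. Thus $\area_{\C\setminus\Gamma}(G)\le CC_2N$. Dividing by $N$,
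\begin{equation}\label{areabound}
\area_Y(E)\le7(2B)^6(CC_2+4\pi).
\end{equation}

Lemma \ref{sqrt}, together with \eqref{small} and \eqref{areabound}, gives \eqref{self}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: Expansivity]
If the theorem fails, then by Proposition \ref{uncut} there is an uncut $B$-continuum $Z$ for some $B\ge1$. We claim that $n_d(Z)$ is bounded along a sequence of depths $d\to\infty$.

Suppose first that, for some $N$, only finitely many $Z_t$ lie in a singular piece of depth $N$. Apply \eqref{passes} with $d=0$. The exponent $j$ is at most $N$ plus the number of those $Z_t$, whatever $s$ is. The claim follows from Proposition \ref{zero}.

Suppose next that all $Y_N$ exist but $c$ is not combinatorially recurrent, so that $c$ never returns to some $Y_N$. Apply \eqref{passes} with $d=0$ again. If singular pieces of depth at least $N$ occurred at two times $t<t'$, we would have $c_{t'-t}\in Y_N$. Hence $j\le N+1$, and the claim follows as before.

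In the remaining case $c$ is combinatorially recurrent and the orbit of $Z$ enters every $Y_N$ infinitely often. By Lemma \ref{slow} there are arbitrarily large $N$ with $m(N)\ge N/3$. For such an $N$, let $s\ge0$ be the first time with $Z_s\subset Y_N$. In \eqref{passes} with $d=N$ we then have $j\le1$. By Proposition \ref{apriori}, $n_{N+s}(Z)\le C_1C_3$. This proves the claim.

Now take distinct points $z,w\in Z$. By the claim, their hyperbolic distance is bounded in pieces of arbitrarily large depth. By \eqref{koebe} these pieces contain a fixed disk about $z$. All iterates of $f$ omit $\Gamma$ on this disk, so it lies in the Fatou set by Montel's theorem. This is impossible, since the Julia set is $\C$.
\end{proof}

\end{document}
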